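\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem*{claim*}{Claim}
\newcommand{\G}{\mathbb G}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\QZ}{\mathbb Q_p/\mathbb Z_p}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Gpd}{\mathrm{Gpd}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
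\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\UC}{UC}
\DeclareMathOperator*{\colim}{colim}

\title{Ultra-commutative ring spectra and topological automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the spectra of topological automorphic forms attached to compact unitary Shimura varieties refine to \emph{ultra-commutative global ring spectra}, at every prime and every chromatic height. For small level the refinement is unique up to contractible choice. More generally, we construct norms on tempered cohomology from an action of isogenies on a scheme in characteristic $p$ that satisfies a Frobenius congruence. The proof treats a norm as a map of $G$-global ring spectra and shows that such maps form a discrete space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
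\tableofcontents

\section*{Introduction}
A representation of a subgroup $H\subset G$ can be induced to $G$ in two ways: by taking the direct sum of its translates, or by taking their tensor product. The first construction gives the transfers of equivariant $K$-theory, and every genuine equivariant cohomology theory has an analogue of it. The second gives the \emph{norms}. These are additional structure, which an $E_\infty$-multiplication does not provide, and they have been central to the subject since the work of Hill, Hopkins, and Ravenel \cite{HHR}.

Schwede's \emph{ultra-commutative ring spectra} \cite{Sch} organize a multiplicative cohomology theory for all finite groups at once, together with coherent restrictions, transfers, and norms. Geometry supplies examples like $K$-theory and bordism, and every $E_\infty$-ring gives an example through its Borel theory. For theories that come from algebraic geometry, on the other hand, there is usually no pointset model from which norms could be read off.

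\subsection*{Tempered cohomology and the problem of norms}
Lurie \cite{EllIII} attaches to an $E_\infty$-ring with an oriented $p$-divisible group $\G$ an equivariant theory, its \emph{tempered cohomology}. Its value at an abelian group $K$ is the ring of functions on $\Hom(K^\vee,\G)$. It differs from the Borel theory as soon as $\G$ has an \'etale part in characteristic $p$. The main examples of large height are the spectra of \emph{topological automorphic forms} of Behrens and Lawson \cite{BL}, where $\G$ is a summand of the $p$-divisible group of the universal abelian scheme over a Shimura variety of type $U(1,n-1)$.

Gepner, Linskens, and Pol \cite{GLP} represent tempered cohomology by an $E_\infty$-algebra in global spectra, and Balderrama, Davies, and Linskens \cite{BDL} add further additive transfers. Neither construction provides norms. To our knowledge it has been open whether topological automorphic forms of height $n\ge2$ have them, even for a single group $G$ of order $p$. We settle this for compact Shimura varieties.

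\begin{introthm}[see Theorem~\ref{thm:taf}]\label{thmA}
Let $p$ be any prime and $n\ge1$. Let $\mathrm{TAF}$ be a spectrum of topological automorphic forms of height $n$ whose defining central simple algebra is a division algebra. Then its tempered cohomology is represented by an ultra-commutative global ring spectrum. If the level is sufficiently small, the space of such refinements of the global $E_\infty$-ring is contractible.
\end{introthm}

In particular, the genuine $G$-spectra $\mathrm{TAF}_G$ are strictly commutative $G$-ring spectra, compatibly for all finite $G$.

\subsection*{Hecke structures}
Theorem~\ref{thmA} is a case of a version of Lurie's realization theorem with norms. The input is a \emph{versal family}: an $\Fp$-scheme $M$ with a one-dimensional $p$-divisible group that controls its deformations, subject to an affineness condition on the height strata (Definition~\ref{def:versal}). A \emph{Hecke structure} assigns to a point $x$ of $M$ and a finite subgroup $C$ of its $p$-divisible group a new point $x/C$. We ask that this be transitive, and that dividing by the kernel of Frobenius give the Frobenius of $M$.

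\begin{introthm}[see Theorem~\ref{thm:main}]\label{thmB}
Let $T$ be the tempered cohomology of a versal family $M$. The space of ultra-commutative structures on $T$ is discrete. Every Hecke structure on $M$ determines a point of it, whose norms are given on geometric fixed points by $x\mapsto x/C$. If $M$ is proper and has a Hecke structure, the space is contractible.
\end{introthm}

So infinitely many coherence conditions reduce to two identities in classical algebraic geometry. We work with finite groups and $p$-complete theories throughout. Non-compact Shimura varieties of dimension at least two do not satisfy our affineness condition, and we do not treat them.

\subsection*{Rigidity through $G$-global homotopy theory}
Our starting point is an idea of Lenz and Stahlhauer \cite{LS}. They found a universal property for global spectra by treating $G$-global homotopy theory for all $G$ together, where the single category of global spaces did not suffice. We use this change of perspective, though not their theorems on stabilization, to make norms rigid.

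A norm is a map $N_H^GT_H\to T_G$ of ring $G$-spectra, and spaces of such maps are hard to control. We ask instead for a map of \emph{$G$-global} rings. This includes norms from $L\times H$ to $L\times G$ for all $L$, which together encode a homomorphism of $p$-divisible groups. After $K(t)$-localization the homomorphism is forced to be a quotient map, and what remains is a point of $M$ with prescribed $p$-divisible group. Such points form a set. Coherence is then automatic, and it only remains to check that the answers at different heights agree. That is where the Frobenius congruence enters.

\subsection*{Related work}
The description of power operations by isogenies goes back to Ando \cite{And}. Hecke structures are close relatives of the descent data for level structures of Ando, Hopkins, and Strickland \cite{AHS}, and our congruence is modelled on Rezk's criterion \cite{Rez}. These works concern homotopy groups of Borel theories, whereas we go from the algebra to a coherent genuine structure. Linskens, Meier, and Neugebauer \cite{LMN} classify global $E_\infty$-rings by group-like objects in spectral algebraic geometry. They observe a similar rigidity, for example that global $K$-theory has a discrete space of $E_\infty$-endomorphisms. Proposition~\ref{prop:local} is a $K(t)$-local analogue of the rational descriptions by geometric fixed points due to Wimmer \cite{Wim}. Our access to strictly commutative spectra is the comparison theorem of Lenz, Linskens, and P\"utzst\"uck \cite{LLP}.

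\subsection*{Outline}
Section~\ref{sec:reminder} recalls norms, tempered cohomology, and Lurie's theorem. In Section~\ref{sec:hecke} we state the main theorem and deduce Theorem~\ref{thmA}. Section~\ref{sec:global} reduces the construction of ultra-commutative structures to spaces of $G$-global maps, which Section~\ref{sec:one} computes one height at a time. Section~\ref{sec:heights} compares different heights and completes the proof.

\section{A reminder on norms and tempered cohomology}\label{sec:reminder}
Fix a prime $p$ and $n\ge1$. Categories are $\infty$-categories, $L_t$ denotes $K(t)$-localization for $1\le t\le n$, and $K^\vee=\Hom(K,\QZ)$ for a finite abelian $p$-group $K$.

\subsection{Ultra-commutative ring spectra}
Let $\Gpd$ be the category of finite groupoids, and call a faithful functor a \emph{cover}. A morphism from $Y'$ to $Y$ in $\Span(\Gpd)$ is a span $Y'\xleftarrow{g}W\xrightarrow{f}Y$ in which $f$ is a cover. By \cite[\S9]{BH} there is a functor $Y\mapsto\Sp^Y$ on $\Span(\Gpd)$ sending $BG$ to genuine $G$-spectra and this span to $f_\otimes g^*$, where $f_\otimes$ is the norm. Let $\mathcal E\to\Span(\Gpd)$ be the cocartesian fibration classified by $Y\mapsto\CAlg(\Sp^Y)$.

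A \emph{global $E_\infty$-ring} is a section $R$ of $\mathcal E$ over $\Gpd^\op$ that is cocartesian on covers. We write $R_X$ for its values and $R^X$ for their fixed points. For connected $X$ we write $\Phi^XR$ for the geometric fixed points, and we put $\Phi_t^XR=L_t\Phi^XR$.

\begin{thm}[{\cite[Theorem E]{LLP}}]
Ultra-commutative global ring spectra, for the family of finite groups, are equivalent to sections of $\mathcal E$ over $\Span(\Gpd)$ that are cocartesian on backward covers.
\end{thm}

The cited statement has $\Sp^Y$ in place of $\CAlg(\Sp^Y)$. The two agree because the pointwise tensor product of such sections is their coproduct. We define the space $\UC(R)$ of \emph{ultra-commutative structures} on $R$ as the space of extensions of the section $R$ to $\Span(\Gpd)$.

Let $\A\subset\Gpd$ consist of the groupoids whose automorphism groups are abelian $p$-groups. We use the same terminology for sections over $\A^\op$ and $\Span(\A)$.

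\begin{lemma}\label{lem:kan}
Let $R$ be a global $E_\infty$-ring on $\A$. Its relative right Kan extension $\bar R$ to $\Gpd^\op$ is a global $E_\infty$-ring, and $\UC(\bar R)\simeq\UC(R)$.
\end{lemma}
\begin{proof}
We have $\bar R_Y=\lim g_*R_W$, taken over all $g\colon W\to Y$ with $W\in\A$. By image factorization it suffices to use covers $g$, and the double coset formula then shows that $\bar R$ is cocartesian on covers.

The subcategory $\Span(\A)\subset\Span(\Gpd)$ is full. The backward maps are initial in the category of spans from $Y$ to objects of $\A$, since forgetting the forward leg is right adjoint to their inclusion. So relative right Kan extension along $\Span(\A)\subset\Span(\Gpd)$ exists and is given by the same formula. Hence a section is right Kan extended if and only if its restriction to backward maps is, which proves the lemma.
\end{proof}

From now on all groupoids lie in $\A$. We need two standard properties of norms \cite[Appendices A and B]{HHR}.
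\begin{enumerate}
\item[(N1)] For a cover $f\colon Z\to X$ of connected groupoids, $\Phi^Xf_\otimes\simeq\Phi^Z$. For a $\pi_1$-surjection $g\colon X'\to X$, we have $\Phi^{X'}g^*\simeq\Phi^X$. These symmetric monoidal equivalences are unique, hence coherent, since each $\Phi^X$ is a localization of $\Sp^X$ onto $\Sp$.
\item[(N2)] The norm from $\pi_0^{L\times H}$ to $\pi_0^{L\times G}$ is multiplicative. It is additive modulo transfers from subgroups $L\times G'$ with $G'\subsetneq G$.
\end{enumerate}

\subsection{Tempered cohomology}
Following \cite[\S2]{EllII}, a $p$-divisible group $\G$ over an $E_\infty$-ring $A$ is a functor from connective $\tau_{\ge0}A$-algebras to connective $p$-power torsion $\mathbb Z$-modules. For each finite abelian $p$-group $\Lambda$, the functor $\G[\Lambda]=\Map(\Lambda,\G)$ is finite flat, and $p$ is locally surjective. We abbreviate $\G(\tau_{\ge0}A)$ to $\G(A)$.

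A \emph{preorientation} is a map $\Sigma\QZ\to\G(A)$. For $p$-complete $A$ it is an \emph{orientation} if the identity component is one-dimensional and its Bott map $\omega\to\Sigma^{-2}A$ is an equivalence. Consequently, a homomorphism between oriented $p$-divisible groups that respects the preorientations is an equivalence on identity components.

For connected $X\simeq BK$ put $\widehat X=\tau_{\ge0}\mathrm{map}(X,\Sigma\QZ)$. This is a $\mathbb Z$-module under $\Sigma\QZ$ with cofibre $K^\vee$. Pontryagin duality shows that $X\mapsto\widehat X$ is an anti-equivalence onto the modules under $\Sigma\QZ$ whose cofibre is a finite abelian $p$-group.

Let $\G$ be oriented. Its tempered cohomology $A^X$ is the finite flat $A$-algebra classifying maps $\widehat X\to\G$ under $\Sigma\QZ$ \cite[\S3.5]{EllIII}. Thus $\Spec A^{BK}=\G[K^\vee]$ and $A^{X\times X'}=A^X\otimes_AA^{X'}$, and a $\pi_1$-surjection induces a finite flat map. By \cite[Theorems C and E]{GLP}, see also \cite{BDL}, there is a global $E_\infty$-ring $T_A$ on $\A$, natural in $(A,\G)$, with fixed points $T_A^X=A^X$. We use nothing else about $T_A$. Its Kan extension represents tempered cohomology for all finite groups, since integers prime to $p$ are invertible in $A$.

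\begin{defi}
An \emph{admissible ring of height $t$} is a $K(t)$-local, even, weakly periodic $E_\infty$-ring $A$ with $\pi_0A$ Noetherian, together with an oriented $p$-divisible group $\G$ of height $n$. Its \emph{special fibre} is $\Spec(\pi_0A/I_t)$, where $I_t=(p,v_1,\dots,v_{t-1})$.
\end{defi}

The ring $\pi_0A$ is $I_t$-adically complete, so all its closed points lie in the special fibre. At a geometric point $\Spec k$ of the special fibre we have $\G(k)\cong(\QZ)^{n-t}$.

For any even, weakly periodic, $p$-complete $A$ with $\pi_0A$ Noetherian, the formula for localizations of $MU$-modules \cite{GM} gives
\begin{equation}\label{eq:loc}
\pi_*L_sA=(\pi_*A[v_s^{-1}])^\wedge_{I_s}.
\end{equation}
If $A$ carries an oriented $\G$ of height $n$, then $L_sA$ is therefore admissible of height $s$. Its special fibre is the height $s$ locus of $\Spec\pi_0A/p$.

We call a genuine spectrum $K(s)$-local if all its fixed points are. Localization is computed on fixed points, and the $K(s)$-equivalences are also detected by geometric fixed points. So restrictions and norms preserve $K(s)$-equivalences. Since $A^X$ is finite flat over $A$, we have $L_sT_A\simeq T_{L_sA}$.

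\subsection{Lurie's theorem}
Let $M$ be an $\Fp$-scheme with a one-dimensional $p$-divisible group $\G_M$ of height $n$. A \emph{tag} of a $p$-divisible group $\mathbb H$ over a Noetherian $\Fp$-scheme $S$ is a map $y\colon S\to M$ together with an isomorphism $\alpha\colon\mathbb H\cong y^*\G_M$. For $\mathbb H$ over an $E_\infty$-ring $B$, a tag means a tag over $\pi_0B/p$. Let $M_t\subset M$ be the locus where the identity component has height $t$.

\begin{defi}\label{def:versal}
We call $(M,\G_M)$ a \emph{versal family} if $M$ is smooth, separated, and of finite type, of dimension $n-1$, and if the following hold.
\begin{enumerate}
\item[(V1)] Tags extend uniquely along nilpotent thickenings of Noetherian affine $\Fp$-schemes.
\item[(V2)] Each $M_t$ is contained in an affine open subscheme $U_t\subset M$.
\end{enumerate}
\end{defi}

We fix a versal family and the $U_t$ for the rest of the paper.

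\begin{lemma}\label{lem:tags}
Let $D$ be a Noetherian $\Fp$-algebra that is complete for an ideal $I$. Two tags of a $p$-divisible group over $D$ agree if they agree at a geometric point over each generic point of $\Spec D/I$.
\end{lemma}
\begin{proof}
Since $M$ is separated and the $p^k$-torsion subgroups are finite flat, the tags agree over $(D/I)_{\mathrm{red}}$. By (V1) they agree over every $D/I^k$. The same two properties and $\bigcap I^k=0$ show that they agree over $D$.
\end{proof}

\begin{thm}[Lurie]\label{thm:lurie}
For each affine open $U\subset M$ there is an even, weakly periodic, $p$-complete $E_\infty$-ring $\cO(U)$ with $\pi_0\cO(U)$ Noetherian and $\Spec\pi_0\cO(U)/p=U$. It has the following universal property. For $p$-complete $B$ with $\pi_0B$ Noetherian, $\Map_{\CAlg}(\cO(U),B)$ is the space of oriented $p$-divisible groups over $B$ with a tag that lands in $U$.
\end{thm}

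Here $\cO(U)$ is the oriented deformation ring of $\G_M|_U$; see \cite[Theorems 3.4.1 and 6.0.3, Proposition 4.3.13]{EllII}. Condition (V1) makes $\G_M$ nonstationary and the topology of the deformation ring $p$-adic, and it identifies Lurie's taggings with our tags. The rings $\cO(U)$ form the sheaf used in \cite[Theorem 8.1.4]{BL}; see \cite{Dav}.

\begin{constr}
Put $T(U)=T_{\cO(U)}$ and $T=\lim_UT(U)$, the limit running over all affine opens of $M$. This is the \emph{tempered cohomology of the family}. By Zariski descent it is the finite limit associated with any finite affine cover. Put $A_t=L_t\cO(U_t)$, an admissible ring of height $t$ with a tautological tag.
\end{constr}

\begin{lemma}\label{lem:fracture}
\begin{enumerate}
\item The maps $T\to T(U_t)$ and $T(V)\to T(V\cap U_t)$, for $V$ affine, are $K(t)$-equivalences. In particular $L_tT\simeq T_{A_t}$.
\item If $B$ is admissible of height $t$, then $\Map_{\CAlg}(A_t,B)$ is the space of tagged oriented $p$-divisible groups over $B$.
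\item We have $T\simeq\lim_SL_ST$, where $S=\{t_1<\dots<t_k\}$ runs over the non-empty subsets of $\{1,\dots,n\}$ and $L_S=L_{t_1}\cdots L_{t_k}$. Each $L_ST$ is of the form $T_A$ for an admissible $A$.
\item For $s<t$, the map $L_sT\to L_sL_tT$ is induced by a map $A_s\to L_sA_t$ that respects $p$-divisible groups and tags.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:loc}, $L_t\cO(V)$ only depends on the formal neighbourhood of $V\cap M_t$. This gives the statement about $T(V)$ in (1), and the rest of (1) follows from a finite affine cover.

For (2), a tag of an oriented group sends the closed points of $\Spec\pi_0B/p$ to $M_t$. It therefore lands in $U_t$, and Theorem~\ref{thm:lurie} applies.

The fixed points of each $T(U)$ are $p$-complete. They are $E(n)$-local because $(p,v_1,\dots,v_n)$ is the unit ideal. So the fixed points of $T$ are $K(1)\vee\dots\vee K(n)$-local, and (3) is the chromatic fracture cube \cite{ACB}, combined with (1).

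The map in (4) is $L_s\cO(U_s)\to L_s\cO(U_s\cap U_t)\simeq L_s\cO(U_t)\to L_sA_t$.
\end{proof}

\section{Hecke structures}\label{sec:hecke}
\subsection{The main theorem}
\begin{defi}
A \emph{Hecke structure} on $M$ assigns to every Noetherian $\Fp$-scheme $S$, every $x\colon S\to M$, and every finite flat subgroup $C\subset x^*\G_M$ a tag $(x/C,\alpha)$ of $x^*\G_M/C$. The assignment is natural in $S$, and it satisfies the following identities of tags.
\begin{enumerate}
\item[(H1)] We have $x/0=x$, and $(x/C)/(C'/C)=x/C'$ for $C\subset C'$.
\item[(H2)] If $C$ is the kernel of the relative Frobenius $F$, then $x/C=\mathrm{Frob}_M\circ x$, and $\alpha$ is induced by $F$.
\end{enumerate}
\end{defi}

\begin{thm}\label{thm: main}\label{thm:main}
Let $T$ be the tempered cohomology of a versal family $M$.
\begin{enumerate}
\item The space $\UC(T)$ is discrete.
\item A Hecke structure determines a point of $\UC(T)$. For $H\subset G$ and $C=(G/H)^\vee$, its norm $\Phi_t^{BH}T\to\Phi_t^{BG}T$ classifies the quotient $\G/C$, with the induced map from $H^\vee$ and with the tag $x/C$.
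\item If $M$ is proper and has a Hecke structure, then $\UC(T)$ is contractible.
\end{enumerate}
\end{thm}

The remaining sections are devoted to the proof. We first explain how the theorem applies to Shimura varieties.

\subsection{Topological automorphic forms}
We use the data of \cite[Chapters 5 and 6]{BL}. They consist of an imaginary quadratic field in which $p=u\bar u$ splits, a central simple algebra $\mathsf B$ of dimension $n^2$ over it that is split at $u$ and $\bar u$, an involution and a form of signature $(1,n-1)$, and a level subgroup $K^p$.

The Shimura stack classifies tuples $(\mathsf A,i,\lambda,[\eta])$ up to prime-to-$p$ isogeny. Here $\mathsf A$ is an abelian scheme of dimension $n^2$ with an action $i$ of a maximal $\mathbb Z_{(p)}$-order of $\mathsf B$, $\lambda$ is a compatible prime-to-$p$ polarization up to scalars, and $[\eta]$ is a $K^p$-level structure. Under Morita equivalence, $\mathsf A[u^\infty]$ corresponds to a $p$-divisible group $\G_M$ of height $n$, which is required to have dimension one. Let $M$ be the special fibre of this stack. If $\mathsf B$ is a division algebra and $K^p$ is sufficiently small, then $M$ is a smooth projective $\Fp$-scheme of dimension $n-1$ \cite[\S5]{Kot}, \cite[Chapter 6]{BL}. By definition, $\mathrm{TAF}=\lim_U\cO(U)$.

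\begin{prop}\label{prop:shimura}
In this situation $M$ is a versal family, and it has a Hecke structure.
\end{prop}
\begin{proof}
Condition (V1) is the Serre--Tate theorem \cite[Chapter 7]{BL}.

For (V2) we show that the line bundle $\omega=\omega_{\G_M}$ is ample. The Hodge bundle of $\mathsf A$ is $\omega^{\oplus n}\oplus\omega_{\G_M^\vee}^{\oplus n}$, and its determinant is ample \cite[Theorem 7.2.4.1]{Lan}. The Hodge filtration identifies the determinant of the Dieudonn\'e module of $\G_M$ with $\omega\otimes(\det\omega_{\G_M^\vee})^{-1}$. The conjugate filtration identifies it with the $p$-th power of this line bundle. Hence the $(p-1)$-st power of the Hodge determinant is $\omega^{2n(p-1)}$, and $\omega$ is ample.

Now $M_t$ is the non-vanishing locus of the section $v_t$ of $\omega^{p^t-1}$ on the closed subscheme $V(I_t)\subset M$. A power of $v_t$ extends to a section over $M$. The non-vanishing locus of the extension is affine and contains $M_t$.

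To define the Hecke structure, let $C\subset x^*\G_M$ have order $p^k$. It corresponds to a subgroup $C_u\subset\mathsf A[u^k]$ stable under $i$. Let $C_{\bar u}\subset\mathsf A[\bar u^k]$ be its annihilator under the Weil pairing of $\lambda$, and let $\pi\colon\mathsf A\to\mathsf A'$ be the quotient by $C_u\times C_{\bar u}$. This kernel is maximal isotropic in $\mathsf A[p^k]$. So there is a unique prime-to-$p$ polarization $\lambda'$ with $\pi^\vee\lambda'\pi=p^k\lambda$. Transporting $i$ and $\eta$ along $\pi$ defines $x/C$, and $\pi$ induces $\alpha$.

An $i$-linear isogeny of $p$-power degree with $\pi^\vee\lambda'\pi=p^k\lambda$ has a kernel that is maximal isotropic in $\mathsf A[p^k]$. Its kernel is therefore determined by its $u$-part. Applied to a composite of two such isogenies, this gives (H1). The relative Frobenius $\mathsf A\to\mathsf A^{(p)}$ is such an isogeny for $k=1$, and it carries $i$ and $[\eta]$ to their Frobenius twists. This gives (H2).
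\end{proof}

For arbitrary $K^p$, choose a sufficiently small open normal subgroup, with quotient $\Gamma$. By \'etale descent, the tempered cohomology at level $K^p$ is $T^{h\Gamma}$, where $T$ belongs to the smaller level.

\begin{thm}\label{thm:taf}
If $\mathsf B$ is a division algebra, the tempered cohomology of $\mathrm{TAF}$ is represented by an ultra-commutative global ring spectrum for every level $K^p$. For sufficiently small $K^p$, its space of ultra-commutative structures is contractible.
\end{thm}
\begin{proof}
For small level, combine Proposition~\ref{prop:shimura}, Theorem~\ref{thm:main}, and Lemma~\ref{lem:kan}. In general, contractibility implies that the $\Gamma$-action on $T$ lifts to the ultra-commutative refinement. The forgetful functor preserves limits, so we can take homotopy fixed points.
\end{proof}

\section{Norms as maps of $G$-global ring spectra}\label{sec:global}
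\subsection{Reduction to spaces of maps}
For $Y\in\A$, a \emph{$Y$-global ring} is a section of $\mathcal E$ over $(\A_{/Y})^\op$ that is cocartesian on covers. For $Y=BG$ these are the $E_\infty$-algebras in $G$-global spectra for our family of groups; compare \cite[Theorem E]{LLP}. A global $E_\infty$-ring $R$ restricts to a $Y$-global ring $R|_Y$.

\begin{constr}
Let $f\colon W\to Y$ be a cover. A $W$-global ring $P$ has a norm $f_\otimes P$. This is the $Y$-global ring whose value at $X\to Y$ is the norm of $P_{X\times_YW}$ along $X\times_YW\to X$. For a global $E_\infty$-ring $R$ we put
\[
\Nm_f(R)=\Map\big(f_\otimes(T|_W),R|_Y\big).
\]
This preserves limits in $R$.

Let $a\in\Nm_f(R)$, let $X\to Y$ be a map with $X$ connected, and let $Z$ be a component of $X\times_YW$. The restriction of $f_\otimes T$ to $X$ is the coproduct of the norms from these components. So $a$ has a \emph{component} $a_Z\in\Nm_{Z\to X}(R)$.
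\end{constr}

A \emph{system of norms} on $T$ is a choice of an element $a_q\in\pi_0\Nm_f(T)$ for every span $q=(Y'\leftarrow W\xrightarrow{f}Y)$ in $\A$, subject to three conditions. The choice is invariant under isomorphisms of spans, it gives the identity on backward maps, and it is closed under composition. Here the composite of $a_q$ with $a_{q'}$ is $a_{q'}$ precomposed with the restriction and norm of $a_q$ along $q'$.

\begin{prop}\label{prop:reduction}
Suppose that all the spaces $\Nm_f(T)$ are discrete. Then $\UC(T)$ is a retract of the set of systems of norms. The retraction sends a system to a structure whose norm along $f\colon W\to Y$ is the value of $a_f$ at $Y$.
\end{prop}
\begin{proof}
Let $\mathcal S$ be the following category of spans. Its objects are the arrows $X\to Y$ in $\A$, its backward maps are arbitrary squares, and its forward maps are the pullback squares along covers of $Y$. Source and target define functors $\sigma,\tau\colon\mathcal S\to\Span(\A)$. The identity arrows define a common section $\delta$.

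A morphism from $X'\to Y'$ to $X\to Y$ over the span $Y'\leftarrow W\to Y$ is a map $X\times_YW\to X'$ over $Y'$. So $\tau$ is a cartesian fibration with fibres $(\A_{/Y})^\op$. In particular it is exponentiable \cite[\S B.3]{HA}, and we can form $\mathcal P=\tau_*\sigma^*\mathcal E\to\Span(\A)$.

An object of $\mathcal P$ over $Y$ is a section of $\mathcal E$ over $(\A_{/Y})^\op$. Over a single span, $\mathcal S$ is the mapping cylinder of $X\mapsto X\times_YW$, and $\mathcal E$ is cocartesian. Hence a morphism $R'\to R$ over the span is a map $f_\otimes(R'|_W)\to R$.

The ring $T$ gives a section $Y\mapsto T|_Y$ of $\mathcal P$ over $\A^\op$. The spaces of morphisms between its values over a span are the $\Nm_f(T)$. As these are discrete, the space of extensions of this section to $\Span(\A)$ is the set of systems of norms. By the definition of $\mathcal P$, it is also the space of extensions of $\sigma^*T$ from the backward maps to $\mathcal S$. Pulling back along $\sigma$ and $\delta$ exhibits $\UC(T)$ as a retract of it.
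\end{proof}

\subsection{$K(t)$-local $Y$-global rings}
Let $\J_Y$ be the category of connected groupoids over $Y$, and let $\J_Y^s$ be its subcategory of $\pi_1$-surjections. By (N1), the geometric fixed points of a $Y$-global ring form a presheaf on $\J_Y^s$. Write $\Cov(X)$ for the groupoid of connected covers of $X$. By image factorization, the right Kan extension of a presheaf from $\J_Y^s$ to $\J_Y$ is given at $X$ by its limit over $\Cov(X)$.

\begin{prop}\label{prop:local}
Let $P$ and $R$ be $Y$-global rings, and let $R$ be $K(t)$-local.
\begin{enumerate}
\item The presheaf $R^\bullet$ on $\J_Y$ is right Kan extended from $\Phi_t^\bullet R$. That is, $R^{BG}\simeq\prod_{H\subset G}(\Phi_t^{BH}R)^{hG/H}$.
\item We have $\Map(P,R)\simeq\Nat_{\J_Y^s}(\Phi^\bullet P,\Phi_t^\bullet R)$, where the right hand side consists of transformations of presheaves of $E_\infty$-rings.
\end{enumerate}
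\end{prop}
\begin{proof}
For a $G$-spectrum $E$, consider the map $L_t(E^G)\to\prod_H(L_t\Phi^HE)^{hG/H}$. Both sides are exact in $E$. By isotropy separation we may thus assume that $E$ has non-trivial geometric fixed points at a single subgroup $H$. Then $E^G=(\Phi^HE)_{hG/H}$, and the map is the additive norm from homotopy orbits to homotopy fixed points. It is an equivalence by $K(t)$-local Tate vanishing \cite{GS,HS}. This proves (1).

Let $\mathcal C(X)$ be the $K(t)$-localization of $\Sp^X$. Geometric fixed points define a symmetric monoidal functor $\mathcal C(X)\to\Fun(\Cov(X),\Sp_{K(t)})$ that preserves colimits. By the previous paragraph it preserves mapping spectra out of the unit, hence out of the dualizable generators $\Sigma^\infty_+G/H$. So it is fully faithful. It is essentially surjective, since every spectrum with $G/H$-action arises from a $G$-spectrum concentrated at $H$. Therefore $\CAlg\mathcal C(-)$ is the right Kan extension, from $\J_Y^s$ to $\J_Y$, of the constant presheaf at $\CAlg(\Sp_{K(t)})$.

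The category $\mathcal B=\J_Y^\op$ has a factorization system whose left class consists of the covers and whose right class is $\mathcal R=(\J_Y^s)^\op$. For a cocartesian fibration over $\mathcal B$, the sections that are cocartesian on the left class are the natural transformations out of the envelope $X\mapsto\mathcal R_{/X}$ \cite[\S2]{BHS}. So the category of $K(t)$-local $Y$-global rings is
\[
\Nat_{\mathcal B}\big(\mathcal R_{/-},\CAlg\mathcal C\big)\simeq
\Nat_{\mathcal R}\big(\mathcal R_{/-},\CAlg(\Sp_{K(t)})\big)\simeq
\Fun\big(\mathcal R,\CAlg(\Sp_{K(t)})\big).
\]
This equivalence is $\Phi_t^\bullet$. Applying it to $L_tP$ and $R$ gives (2).
\end{proof}

\section{Norms at a single height}\label{sec:one}
Throughout this section, $A$ is admissible of height $t$.

\subsection{Geometric fixed points and quotients}
A geometric point of the special fibre of $A^{BG}$ is a geometric point $\Spec k$ of the special fibre of $A$ together with a homomorphism $G^\vee\to\G(k)$. The locus where this homomorphism is injective is open and closed, because the \'etale rank of $\G$ is constant on the special fibre. By completeness it defines an idempotent $\varepsilon\in\pi_0A^{BG}$.

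\begin{lemma}\label{lem:phi}
We have $\Phi_t^{BG}T_A\simeq A^{BG}[\varepsilon^{-1}]$. In particular, this ring is admissible of height $t$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:local}(1), $\Phi_t^{BG}T_A$ is the direct factor of $A^{BG}$ cut out by the largest idempotent that restricts to zero on all proper subgroups. A homomorphism $G^\vee\to\G(k)$ factors through $H^\vee$ for a proper subgroup $H$ if and only if it is not injective. So that idempotent is $\varepsilon$.
\end{proof}

Fix now a cover $f\colon W=BH\to Y=BG$, and put $B=\Phi_t^YT_A$. Let $\lambda\colon\widehat Y\to\G(B)$ be the tautological map. The fibre of $\widehat Y\to\widehat W$ is the discrete group $C=(G/H)^\vee$. The map $\lambda$ embeds $C$ at all closed points of $\pi_0B$, so $C$ acts freely on $\G_B$.

\begin{lemma}\label{lem:quotient}
The quotient $\G_B/C$ is an oriented $p$-divisible group of height $n$. A homomorphism from it to a $p$-divisible group $\G'$ is a homomorphism $\G_B\to\G'$ together with a nullhomotopy on $C$.
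\end{lemma}
\begin{proof}
Sheafification for the finite flat topology does not change the functors $\G[\Lambda]$, and these determine $\G$. So $p$-divisible groups embed fully faithfully into $p$-power torsion sheaves of connective $\mathbb Z$-modules. We form the cofibre $\G_B/C$ there, which gives the universal property. Multiplication by $p$ remains surjective.

The sheaf $\Map(\Lambda,\G_B/C)$ lies over the constant sheaf on the groupoid $\Map(\Lambda,\Sigma C)$ of extensions $\widetilde\Lambda$ of $\Lambda$ by $C$. The fibre over $\widetilde\Lambda$ is the fibre of $\G_B[\widetilde\Lambda]\to\G_B[C]$ over $\lambda$, which is finite flat. The automorphism group $\Hom(\Lambda,C)$ of the extension acts freely on it. So $\Map(\Lambda,\G_B/C)$ is finite flat.

Finally, $\G_B\to\G_B/C$ is a $C$-torsor. It is thus an isogeny and an equivalence on identity components, so the induced preorientation is an orientation.
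\end{proof}

Let $\I\subset\J_Y$ be the full subcategory of $\pi_1$-surjections $X\to Y$, and let $\I^s=\I\cap\J_Y^s$. For $X\in\I$ the groupoid $Z(X)=X\times_YW$ is connected, and $\widehat{Z(X)}=\widehat X/C$.

\begin{prop}\label{prop:ghost}
The space $\Nat_{\I^s}(\Phi^{Z(\bullet)}T,\Phi_t^\bullet T_A)$ is equivalent to the set of tags of $\G_B/C$. The equivalence is natural in $A$ and in isomorphisms of covers.
\end{prop}
\begin{proof}
\emph{Step 1. Passing from geometric to genuine fixed points.}
By Lemmas~\ref{lem:fracture}(1) and~\ref{lem:phi}, we have $\Phi_t^{Z(X)}T=A_t^{Z(X)}[\varepsilon^{-1}]$. So our space is the union of those components of $\Nat_{\I^s}(A_t^{Z(\bullet)},\Phi_t^\bullet T_A)$ where each $\varepsilon$ is sent to $1$.

Put $O_X=A^X\otimes_{A^Y}B$. The idempotent of $B$ maps to $1$ in $\Phi_t^{X'}T_A$ if $X'\to Y$ is $\pi_1$-surjective, and to $0$ otherwise. By Proposition~\ref{prop:local}(1), $O_\bullet$ is therefore the right Kan extension of $\Phi_t^\bullet T_A$ from $\I^s$ to $\I$. Hence
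\[
\Nat_{\I^s}(A_t^{Z(\bullet)},\Phi_t^\bullet T_A)\simeq\Nat_\I(A_t^{Z(\bullet)},O_\bullet).
\]

\medskip\noindent\emph{Step 2. Transformations are homomorphisms.}
Evaluating a transformation at the terminal object $Y$ of $\I$ gives a map $A_t^W\to B$. By Lemma~\ref{lem:fracture}(2), this is a tagged oriented $p$-divisible group $\G'$ over $B$ together with a map $\widehat W\to\G'(B)$ under $\Sigma\QZ$. The remaining datum is a natural map $B\otimes_{A_t^W}A_t^{Z(X)}\to O_X$ of finite flat $B$-algebras. On functors of points, this is a transformation
\begin{equation}\label{eq:points}
\Map_{\widehat Y/}(\widehat X,\G_B)\longrightarrow\Map_{\widehat Y/}(\widehat X,\G'),\qquad X\in\I.
\end{equation}

\begin{claim*}
The objects $\widehat X$ with $X\in\I$ are dense in the category of connective $p$-power torsion $\mathbb Z$-modules under $\widehat Y$.
\end{claim*}
These objects are the modules under $\widehat Y$ whose cofibre is a finite abelian $p$-group. Taking cofibres is conservative, preserves colimits, and identifies the relevant slice categories. So it suffices to show that finite abelian $p$-groups are dense in connective torsion modules.

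For such a module $N$, the presheaf $\Map(-,N)$ on finite abelian $p$-groups preserves finite products. On product-preserving presheaves, the underlying space of the realization is computed by $F\mapsto\colim_kF(\mathbb Z/p^k)$. Indeed, both functors preserve sifted colimits and they agree on representables. As $N$ is torsion, $\colim_k\Map(\mathbb Z/p^k,N)\simeq\Omega^\infty N$. This proves the claim.

It follows that \eqref{eq:points} is the same as a homomorphism $\G_B\to\G'$ under $\widehat Y$. Since $\widehat W=\widehat Y/C$, Lemma~\ref{lem:quotient} now identifies $\Nat_\I(A_t^{Z(\bullet)},O_\bullet)$ with the space of pairs $(\G',\bar\varphi)$. Here $\G'$ is tagged and oriented, and $\bar\varphi\colon\G_B/C\to\G'$ respects the preorientations.

\medskip\noindent\emph{Step 3. The condition on idempotents.}
The condition of Step 1 can be checked at the geometric points $\Spec k$ of the special fibre of $B$. It says that every injection $K^\vee\to\G(k)$ extending $\lambda$ induces an injection $K^\vee/C\to\G'(k)$. Every finite subgroup of $\G(k)$ containing $G^\vee$ occurs as such a $K^\vee$. So the condition says that $\bar\varphi$ is injective on $k$-points.

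Both groups of $k$-points are isomorphic to $(\QZ)^{n-t}$, so $\bar\varphi$ is then bijective on them. It is an equivalence on identity components because it respects the orientations. Thus it is an isomorphism at all closed points, and hence an equivalence by finite flatness. Conversely, equivalences satisfy the condition. The space of pairs $(\G',\bar\varphi)$ with $\bar\varphi$ an equivalence is the set of tags of $\G_B/C$.
\end{proof}

By Proposition~\ref{prop:local}(2) and (N1), an element $a\in\Nm_f(T_A)$ restricts to a transformation as in Proposition~\ref{prop:ghost}. We call the corresponding tag the \emph{tag of $a$}.

\begin{cor}\label{cor:set}
Let $f\colon W\to Y$ be any cover. Consider the groupoid of pairs $(X,Z)$, where $X\to Y$ is a connected cover and $Z$ is a component of $X\times_YW$. Taking the tags of the components $a_Z$ identifies $\Nm_f(T_A)$ with the limit of the sets of tags over this groupoid. In particular, $\Nm_f(T_A)$ is discrete.
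\end{cor}
\begin{proof}
Taking images in $Y$ defines a functor $\J_Y^s\to\Cov(Y)$. Its fibre over $X$ is the category $\I^s$ formed for $X$. On this fibre, (N1) identifies $\Phi^\bullet(f_\otimes T)$ with the coproduct over all $Z$ of the presheaves $X'\mapsto\Phi^{X'\times_XZ}T$. Now apply Propositions~\ref{prop:local}(2) and~\ref{prop:ghost}.
\end{proof}

\subsection{Tags on homotopy groups}
To compare tags at different heights, we need to describe them in a way that makes sense beyond the locus where $\lambda$ is injective.

\begin{constr}\label{constr:pi0}
Let $f\colon W=BH\to Y=BG$ be a cover. Let $E$ be one of the tagged rings $\cO(U)$ or $A_t$, and let $b\colon f_\otimes T_E\to T_A$ be a map of $Y$-global rings. Taking norms of elements and applying $b$ gives maps
\[
N\colon\pi_0E^{BL\times W}\to\pi_0A^{BL\times Y}=\pi_0A^{BL}\otimes_{\pi_0A}\pi_0A^Y,
\]
natural in the abelian $p$-group $L$.

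Let $z\colon\pi_0A^Y\to D$ be a map to an $\Fp$-algebra that kills all transfers from proper subgroups of $G$. By Frobenius reciprocity, $1\otimes z$ kills the transfers from the subgroups $L\times G'$ with $G'\subsetneq G$. So $N_z=(1\otimes z)N$ is a ring homomorphism by (N2). We restrict it to $\pi_0E^{BL}$. For $L=1$ this gives a point $y_z\colon\Spec D\to M$, and for varying $L$ it gives a homomorphism
\[
\varphi_z\colon\G_D\to y_z^*\G_M.
\]
The pair $(y_z,\varphi_z)$ is natural in $D$ and $A$. It does not change if $b$ is extended along a map of tagged rings $E\to E'$.

By Lemma~\ref{lem:fracture}(1), any $a\in\Nm_f(T_A)$ extends uniquely to $E=\cO(U_t)$ and to $E=A_t$. So the construction applies to $a$.
\end{constr}

\begin{lemma}\label{lem:pi0}
Let $(y,\alpha)$ be the tag of $a\in\Nm_f(T_A)$, and let $z$ be the projection to $\pi_0B/p$. Then $y_z=y$, and $\varphi_z$ is the quotient map to $\G/C$ followed by $\alpha$.
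\end{lemma}
\begin{proof}
The map $z$ kills transfers because it factors through geometric fixed points. Norms of elements define maps of spaces $\Omega^\infty A_t^{Z(X)}\to\Omega^\infty A^X\to\Omega^\infty O_X$, natural in $X\in\I$. By (N1), their composite with the projection to $\Omega^\infty\Phi_t^XT_A$ comes from the transformation induced by $a$ on geometric fixed points. Since $\Omega^\infty O_\bullet$ is right Kan extended from $\I^s$, these maps underlie the transformation in Step 1 of the proof of Proposition~\ref{prop:ghost}. Now take $X=BL\times Y$ and pass to $\pi_0$.
\end{proof}

From now on we fix a Hecke structure on $M$, except in the proof of Theorem~\ref{thm:main}(1).

\begin{defi}
Suppose that $\G$ has a tag $x$ over $A$, and let $f\colon W\to Y$ be any cover. An element $a\in\Nm_f(T_A)$ is a \emph{Hecke element} if the following holds for every connected $X$ over $Y$ and every component $Z$ of $X\times_YW$: the tag of $a_Z$ is $x/C$, where $C$ is the fibre of $\widehat X\to\widehat Z$. An element of $\Nm_f(T)$ is a Hecke element if its image in $\Nm_f(T_{A_t})$ is one for every $t$.
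\end{defi}

\begin{lemma}\label{lem:hecke}
\begin{enumerate}
\item If $A$ is tagged, $\Nm_f(T_A)$ contains exactly one Hecke element. It is preserved by maps of tagged admissible rings of height $t$.
\item Identities are Hecke elements, and the Hecke elements of the sets $\pi_0\Nm_f(T)$ are closed under composition.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pi0} and the naturality of norms, the tag at $(X,Z)$ is pulled back from the tag at the image of $X$ in $Y$. So it suffices to test the Hecke condition on covers $X\to Y$. The tags $x/C$ are natural in $A$ and in isomorphisms of pairs $(X,Z)$. Thus (1) follows from Corollary~\ref{cor:set}.

The statement about identities is the condition $x/0=x$. For composites we localize at $K(t)$. Each component of a composite of Hecke elements is a composite of Hecke elements $a$ and $a'$ for connected covers $Z\to Z'$ and $Z'\to X$. Its norm map $N$ is the composite of the two norm maps.

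Let $z$ be the projection of $\pi_0A_t^X$ to $D=\pi_0(\Phi_t^XT)/p$, and let $C'\subset C$ be the subgroups belonging to $Z'$ and $Z$. For $L=1$, the map $N_z$ of $a'$ is a ring map $z'\colon\pi_0A_t^{Z'}\to D$. It factors through $\pi_0\Phi_t^{Z'}T$ and classifies $x/C'$ with the map to $\G/C'$ induced by $\lambda$. For general $L$, the map $N_z$ of $a'$ is $\varphi_z(a')^*\otimes z'$. Hence the composite has point $y_{z'}(a)=(x/C')/(C/C')$ and homomorphism $\varphi_{z'}(a)\circ\varphi_z(a')$. By (H1) and Lemma~\ref{lem:pi0}, its tag is $x/C$.
\end{proof}

\section{Comparing different heights}\label{sec:heights}
The last ingredient is the following compatibility, which is the only place where (H2) is used.

\begin{prop}\label{prop:frobenius}
Let $A$ be tagged and admissible of height $t$, and let $s<t$. Then $\Nm_f(T_A)\to\Nm_f(T_{L_sA})$ preserves Hecke elements.
\end{prop}

We postpone its proof and first deduce the main theorem.

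\subsection{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:fracture}(3), we have $\Nm_f(T)\simeq\lim_S\Nm_f(L_ST)$. By Corollary~\ref{cor:set}, this is a limit of sets. So Proposition~\ref{prop:reduction} applies, and (1) follows.

More precisely, an element of $\Nm_f(T)$ is a family of elements $a_t\in\Nm_f(T_{A_t})$ such that $a_s$ and $a_t$ have the same image in $\Nm_f(T_{L_sA_t})$ whenever $s<t$. Take each $a_t$ to be the Hecke element. The image of $a_s$ is a Hecke element by Lemmas~\ref{lem:fracture}(4) and~\ref{lem:hecke}(1). The image of $a_t$ is one by Proposition~\ref{prop:frobenius}. So the two images agree, and $\Nm_f(T)$ contains exactly one Hecke element.

By Lemma~\ref{lem:hecke}(2), these elements form a system of norms. It gives a point of $\UC(T)$, whose effect on geometric fixed points is read off from Proposition~\ref{prop:ghost}. This proves (2).

For (3) it suffices to show that every system of norms $(a_q)$ consists of Hecke elements. Compatibility with composition implies that $a_q$ only depends on the forward leg $f$ of $q$, and that the components of $a_f$ are the elements $a_{Z\to X}$. So we have to show that, for every $f\colon BH\to BG$ and every $s$, the tag of $a_f$ over $B=\Phi_s^{BG}T$ is $x/C$.

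We use descending induction on $s$. If $G=1$, then $a_f$ is the identity. If $G\ne1$ and $s=n$, then $B=0$. So assume that $s<n$. By Lemma~\ref{lem:tags}, it suffices to compare the two tags at each generic point $\eta$ of the special fibre $V$ of $B$.

The scheme $V$ is affine. It is open and closed in the restriction of the finite flat $M$-scheme $\G_M[G^\vee]$ to $M_s$. Since $M_s$ is locally cut out by $s-1$ equations, the component of $V$ with generic point $\eta$ has dimension at least $n-s>0$. It is therefore not proper, and so it is not closed in the proper scheme $\G_M[G^\vee]$. Hence $\eta$ specializes to a point over $M_t$ for some $t>s$.

The map $\Spec\pi_0A_t^{BG}/p\to\G_M[G^\vee]$ is flat, and its image contains all points over $M_t$. By going down, $\eta$ lifts to a point $\xi$. This point has height $s$, and $G^\vee$ embeds at it. So it lies in the special fibre of $\Phi_s^{BG}T_{L_sA_t}$.

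By induction, $a_f$ gives a Hecke element over $A_t$. By Proposition~\ref{prop:frobenius}, it also gives a Hecke element over $L_sA_t$. By Lemma~\ref{lem:fracture}(4), the tag of this element at $\xi$ is pulled back from the tag of $a_f$ at $\eta$. So the latter is $x/C$, as required.\qed

\subsection{The Frobenius congruence}
\begin{proof}[Proof of Proposition~\ref{prop:frobenius}]
Let $a$ be a Hecke element and $a'$ its image. Passing to components, we may assume that $f$ is $BH\to BG$. We have to show that the tag of $a'$ over $B'=\Phi_s^{BG}T_{L_sA}$ is $x/C$, where $C=(G/H)^\vee$.

We first check that this tag is computed by Construction~\ref{constr:pi0} for $a$. By Lemma~\ref{lem:fracture}(1), $a'$ extends uniquely over each of $f_\otimes T(U_s)$ and $f_\otimes T(U_s\cap U_t)$, when we start from $f_\otimes T$ and from $f_\otimes T(U_t)$ respectively. Here the map on $f_\otimes T(U_t)$ is the extension of $a$. By uniqueness, the second extension restricts to the first. So by Lemma~\ref{lem:pi0}, the tag of $a'$ is described by the pair $(y_z,\varphi_z)$ of $a$ at $z\colon\pi_0A^{BG}\to\pi_0B'/p$.

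By Lemma~\ref{lem:tags}, it suffices to compare the two tags at a geometric point $\pi_0B'\to k$ of the special fibre. Let $D\subset k$ be the image of $\pi_0A^{BG}$. It is a Noetherian domain of characteristic $p$ in which transfers vanish. It is finite over $\pi_0A$, so any maximal ideal $\mathfrak m\subset D$ contains $I_t$. We have $\mathfrak m\ne0$, since the generic point has height $s\ne t$. Choose a discrete valuation ring in the fraction field of $D$ that dominates $D_{\mathfrak m}$, and let $\mathcal V$ be its completion.

Construction~\ref{constr:pi0} gives $y\colon\Spec\mathcal V\to M$ and $\varphi\colon\G_{\mathcal V}\to y^*\G_M$. On the generic fibre, $\varphi$ is an isogeny with kernel $C$, because this holds over $k$. Let $\bar C\subset\G_{\mathcal V}$ be the closure of this kernel. It is finite flat of order $[G:H]$, and $\varphi$ factors through a homomorphism
\[
\bar\varphi\colon\G_{\mathcal V}/\bar C\to y^*\G_M.
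\]
Let $\kappa$ be an algebraic closure of the residue field of $\mathcal V$.

\begin{claim*}
The homomorphism $\varphi_\kappa$ is an isogeny of degree $[G:H]$, and $(y_\kappa,\varphi_\kappa)$ induces the tag $x/\ker\varphi_\kappa$.
\end{claim*}

The point $z_0\colon\pi_0A^{BG}\to\kappa$ lies in the special fibre and corresponds to a homomorphism $G^\vee\to\G(\kappa)$. Its image is $K^\vee$ for a unique subgroup $K\subset G$. By Lemma~\ref{lem:phi}, $z_0$ is restriction to $K$ followed by a point $z_1$ of $\pi_0\Phi_t^{BK}T_A$.

The groupoid $BK\times_{BG}BH$ has $q=[G:HK]$ components, each equivalent to $B(H\cap K)$. For $w\in\pi_0\cO(U_t)^{BL}$, the restriction of $N(w)$ to $BL\times BK$ is the product of the norms of $w$ along these components. Put $C_1=(K/(H\cap K))^\vee$. As $a$ is a Hecke element, Lemma~\ref{lem:pi0} shows that all $q$ factors have the same image under $1\otimes z_1$. This image is $\varphi_1^*w$, where $\varphi_1\colon\G_\kappa\to(x/C_1)^*\G_M$ is the quotient isogeny. Therefore
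\[
N_{z_0}(w)=(\varphi_1^*w)^q=\varphi_1^*(w^q).
\]
Now $q$ is a power of $p$, say $q=p^m$. The formula says that $y_\kappa=\mathrm{Frob}_M^m\circ(x/C_1)$, and that $\varphi_\kappa$ is $\varphi_1$ followed by the $m$-fold relative Frobenius. Since $\G_M$ is one-dimensional, the degree of $\varphi_\kappa$ is $q\cdot[K:H\cap K]=[G:H]$. By (H1) and (H2), the induced tag is $x/\ker\varphi_\kappa$. This proves the claim.

Comparing degrees, we see that $\bar\varphi$ is an isomorphism over $\kappa$, hence over $\mathcal V$. So $(y,\bar\varphi)$ is a tag of $\G_{\mathcal V}/\bar C$. It agrees with $x/\bar C$ over $\kappa$ by the claim, and hence over $\mathcal V$ by Lemma~\ref{lem:tags}. Restricting to the generic fibre, we find that the tag of $a'$ agrees with $x/C$ over the fraction field of $D$. It therefore agrees with $x/C$ over $k$.
\end{proof}

\end{document}
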